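# An open image theorem for postcritically finite polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a form of Hilbert's irreducibility theorem along backward orbits of polynomials with inseparable reduction. We deduce an unconditional open image theorem for the arboreal Galois representations of postcritically finite polynomials that are unicritical or of prime power degree. It holds at every non-preperiodic base point. We also obtain eventual stability and a zero density theorem for $x^d+c$ in every degree, and classify the polynomials of prime degree that can have a positive density of stable primes.

## 1. Introduction

Let $K$ be a number field and let $f\in K[x]$ have degree $d\ge2$. Write $f^n$ for the $n$-th iterate and $f^{-\infty}(a)=\bigcup_n f^{-n}(a)$. Let $P$ be the union of the forward orbits of the finite critical values. We call $f$ *PCF* if $P$ is finite. We call it *exceptional* if it is conjugate over $\bar K$ to $x^d$ or to a signed Chebyshev polynomial $\pm\mathrm{Ch}_d$. For $t$ transcendental and $a\in K$, put
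$$A=\mathrm{Gal}\big(K(f^{-\infty}(t))/K(t)\big),\quad \Gamma=\mathrm{Gal}\big(\bar K(f^{-\infty}(t))/\bar K(t)\big),\quad G_a=\mathrm{Gal}\big(K(f^{-\infty}(a))/K\big).$$
If $a\notin P$, specialization lets all three groups act on the $d$-ary tree $T$ of preimages of $a$, with $G_a\le A$ and $A=G_a\Gamma$. The central problem is the analogue of Serre's open image theorem: when is $[A:G_a]$ finite [BDGHT]?

### Previous results

Over number fields, general finite index theorems such as [BT] are conditional on Diophantine conjectures and on eventual stability. Unconditional results restrict the base point. They treat particular pairs $(f,a)$, strictly preperiodic points of non-PCF maps $x^{p^k}+c$ [HT], or points outside a thin set for certain PCF maps, including the quadratic ones [BGJT]. For arbitrary base points, the strongest result I know is that of Ji, Song and Xie [JSX]: $G_a$ is not virtually abelian unless $f$ is exceptional.

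Three related problems have a similar status.

- **Eventual stability** asks whether the number of irreducible factors of $f^n(x)-a$ is bounded when $a$ is not periodic. Jones and Levy [JL] proved this for maps with purely inseparable good reduction, which forces prime power degree. It is false for $x^6$ [Tu].
- **Zero density** of the primes dividing an orbit is known for particular families [J, HJM]. Its geometric analogue is settled for polynomials [FR]. The general arithmetic statement is posed as a conjecture in [DML], with a partial result.
- A prime is **stable** for $(f,a)$ if all $f^n(x)-a$ are irreducible modulo it. König [Kö] conjectured that stable primes have density zero when $f$ is not PCF, and proved this in many cases, including prime degree. He noted that his methods cannot treat all $a$ when $f$ is PCF.

### New results

Let $\mathrm{St}(j)\le\Gamma$ be the pointwise stabilizer of level $j$. Restriction to the subtrees at that level gives a homomorphism $\mathrm{ab}_j:\mathrm{St}(j)\to(\Gamma^{\rm ab})^{d^j}$.

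**Theorem 1 (open image).** *Let $f$ be a non-exceptional PCF polynomial that is unicritical or has prime power degree. Let $a\in K$ be any non-preperiodic point.*

1. *$G_a\cap\Gamma$ contains a closed normal subgroup $N$ of $A$ such that $\Gamma/N$ is virtually nilpotent.*
2. *$[A:G_a]<\infty$ if and only if $\mathrm{ab}_j(G_a\cap \mathrm{St}(j))$ is open in $\mathrm{ab}_j(\mathrm{St}(j))$ for every $j\geq 0$.*
3. *If no finite critical point of $f$ is periodic, then $[A:G_a]<\infty$.*

The condition in (2) concerns only the Kummer theory of the numbers $u-b$, with $u\in f^{-j}(a)$ and $b\in P$. It can fail. For $x^2-1$, the group $\Gamma^{\rm ab}\cong\mathbb Z_2^2$ corresponds to the $2$-power roots of $t$ and $t+1$ [Pi], and these functions become multiplicatively dependent at $a=-1/2$.

The main tool also applies to non-PCF maps. Call a finite place $v$ *inseparable* if $f$ is $v$-integral with unit leading coefficient and $f'\equiv0 \pmod v$. A *branch* is a sequence with $\alpha_0=a$ and $f(\alpha_{n+1})=\alpha_n$. Call $(f,a)$ *wild* if the following holds, possibly after a finite extension of $K$ and an affine conjugation:

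> For every branch, some inseparable place ramifies in some $K(\alpha_n)$.

This forces $a$ to be non-periodic. Call $f$ *special* if it is conjugate to $\pm \mathrm{Ch}_d$ or to $x^rh(x)^\ell$ with $\ell\ge2$ and $\gcd(r,\ell)=1$.

**Theorem 2 (Hilbert irreducibility along backward orbits).** *Let $f$ be non-special and $(f,a)$ wild. Let $Y\to\mathbb P^1$ be a morphism of degree at least $2$ from a geometrically irreducible curve over a number field $K'\supseteq K$. Then only finitely many $\alpha\in f^{-\infty}(a)$ lift to $Y(K'(\alpha))$.*

By the usual argument, an absolutely irreducible $\Phi(t,y)\in K'[t,y]$ therefore stays irreducible over $K'(\alpha)$ at $t=\alpha$, for all but finitely many $\alpha\in f^{-\infty}(a)$. Its Galois group there contains the geometric Galois group.

**Proposition 3.** *The pair $(f,a)$ is wild for every non-periodic $a$ in each of these cases:*

- *(a) $d=p^k$ and $f\equiv ux^d+c$ modulo a place above $p$, with $u$ a unit;*
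- *(b) $f$ is PCF of prime power degree;*
- *(c) $f=x^d+c$, where $d$ is arbitrary and $c\neq0$ is integral at the places dividing $d$.*

The only special maps $x^d+c$ are $x^d$ and $x^2-2$, and the latter is covered by [JL]. Taking $\Phi=f(y)-t$, we obtain eventual stability throughout case (c).

**Theorem 4 (prime divisors).** *Let $f$ be non-exceptional and $(f,a)$ wild.*

1. *Suppose that the number of absolutely irreducible factors of $f^m(x)-f^m(y)$ defined over $K$ is unbounded in $m$. This holds if $A=\Gamma$, or if $f=x^d+c$ with $d$ even. Then, for every $b\in K$, the primes dividing some nonzero $f^n(b)-a$ have density zero.*
2. *Let $f=x^d+c$. Outside a set of primes $\mathfrak q$ of density zero, $a$ is periodic modulo $\mathfrak q$ if and only if $\gcd(d,N\mathfrak q-1)=1$.*

**Theorem 5 (stable primes).** *Let $f$ have prime degree, or be as in Proposition 3(a) or (b). The stable primes of $(f,a)$ have density zero for every $a\in K$, unless $f$ is conjugate to $\pm\mathrm{Ch}_d$ or is a PCF composition of unicritical polynomials. In these two cases some $a\in K$ has a positive density of stable primes.*

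We do not prove Theorem 1 for preperiodic base points or for all PCF polynomials, nor König's conjecture in all degrees.

Theorem 2 is a dynamical counterpart of the cyclotomic irreducibility theorem of Dvornicich and Zannier [DZ]. Its proof plays wild ramification against non-archimedean equidistribution, which is also the tool of [JSX].

### Notation

All subgroups are closed, and $H'$ denotes the closed commutator subgroup. For a vertex $u$, let $T_u$ be the subtree rooted at $u$. For a subgroup $H$, let $H_u$ be the group induced on $T_u$ by the stabilizer of $u$ in $H$. By Galois theory, $\Gamma_u$ is the geometric monodromy group at the base point $u$, so $(T_u,\Gamma_u)\cong(T,\Gamma)$.

A subgroup $H\le \Gamma$ is *full at $u$* if $H_u=\Gamma_u$. It is *$m$-full at $u$* if these groups agree on the first $m$ levels of $T_u$. "Deep" means "of sufficiently large level".

The inertia group at $\infty$ is procyclic and transitive on every level. We have $A/\Gamma=\mathrm{Gal}(\hat K/K)$, where $\hat K$ is the constant field of $K(f^{-\infty}(t))$. After a finite extension and a conjugation $f$ is monic, and Puiseux expansions at $\infty$ then give $\hat K\subseteq K(\mu_{d^\infty})$.

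## 2. Covers do not descend along the iterates

Fix $x_0=t$ and $x_i$ with $f(x_{i+1})=x_i$. Put $L_i=\bar K(x_i)$.

**Lemma 2.1** (Zieve and Müller [ZM, Theorem 1.4]). *Let $f$ be non-exceptional and $k_0=\lfloor\log_2(d+2)\rfloor$. Every field between $L_0$ and some $L_j$ lies between $L_i$ and $L_{i+k_0}$ for some $i$.*

We use the classical characterization of Chebyshev polynomials. If a monic quadratic $q$ with distinct roots satisfies
$$q\circ f=q\cdot(f'/d)^2,\tag{1}$$
then $f$ is conjugate to $\pm\mathrm{Ch}_d$.

Call $b$ *heavy* if $f-b=(x-b')^rh^\ell$ with $\ell\ge2$ and $\gcd(r,\ell)=1$. Its fibre has at most $(d+1)/2$ points, so it contains at least half of the zeros of $f'$. Hence there are at most two heavy points. If there are two, $b_1$ and $b_2$, each fibre consists of the simple point $b_i'$ and double points. If moreover $\{b_1',b_2'\}=\{b_1,b_2\}$, then (1) holds.

The next proof uses orbifolds, in the spirit of Pakovich's work on generalized Lattès maps.

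**Lemma 2.2.** *Let $f$ be non-special. Given $n$ and $C$, the following holds for all large $j$. If $M/L_0$ is Galois and $x_n\notin M$, then $ML_j$ contains no nontrivial finite extension of $L_j$ with at most $C$ finite branch points.*

*Proof.* Put $m=n+k_0$. By Lemma 2.1, $M\cap L_j\subseteq L_m$, so $\mathrm{Gal}(ML_j/L_j)\cong\mathrm{Gal}(ML_m/L_m)$. The Galois closure of a counterexample is therefore the last term of a sequence $E_i=E_mL_i$, $m\le i\le j$, in which all $E_i/L_i$ are Galois with the same nontrivial group.

Let $B_i\ne\emptyset$ be the set of finite branch points of $E_i/L_i$, and let $\nu_i(b)$ be the ramification index at $b$. Put
$$\chi_i=-1+\sum_{b\in\bar K}\big(1-1/\nu_i(b)\big).$$
If $e_x$ is the multiplicity of $f$ at $x$, Abhyankar's lemma gives $\nu_{i+1}(x)=\nu_i(f(x))/\gcd(\nu_i(f(x)),e_x)$. Since $\sum_x(e_x-1)=d-1$,
$$\chi_{i+1}\ge-1+\sum_x\big(1-e_x/\nu_i(f(x))\big)=d\chi_i .$$
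A positive $\chi_i$ is at least $1/6$, and $\chi_j<C$. So, for large $j$, four consecutive $\chi_i$ are all negative or all zero.

Suppose they are negative. Then $B_i=\{b_i\}$ and the covers are cyclic of one degree $\ell$. Thus $f-b_i=(x-b_{i+1})^rh^\ell$ with $\gcd(r,\ell)=1$, for three consecutive $i$. As $f$ is not special, $b_i\ne b_{i+1}$. There are at most two heavy points, so $b_{i+2}=b_i$. Then (1) holds, a contradiction.

Suppose they are zero. Then $B_i$ consists of two points of index $2$, the roots of a monic quadratic $q_i$. Equality above shows that all critical points are simple and that $q_i\circ f=q_{i+1}\cdot(f'/d)^2$. If $d\ge3$, then $B_i$ and $B_{i+1}$ both equal the set of critical values. If $f=x^2+c$, then $B_{i+1}$ and $B_{i+2}$ are both fibres of $f$ containing $c$. Either way (1) holds, a contradiction. ∎

**Lemma 2.3.** *Let $f$ be special but not exceptional. After a translation, there are a non-special $g\in\bar K[x]$ and an integer $\ell$ prime to $d$ with $f(0)=0$ and $f(x^\ell)=g(x)^\ell$. For $b\ne0$, the map $x\mapsto x^\ell$ identifies the trees of $(g,b)$ and $(f,b^\ell)$. It also identifies the groups $\Gamma$ of $g$ and $f$. If $f$ is PCF, so is $g$.*

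*Proof.* Write $f=x^rh(x)^\ell$ with $h(0)\ne0$, $h$ nonconstant, $\gcd(r,\ell)=1$ and $\ell$ maximal. Put $g=x^rh(x^\ell)$. Then $g(\zeta x)=\zeta^rg(x)$ for $\zeta\in\mu_\ell$, which gives the bijection of trees.

So the tower of $g$ is the pullback of the tower of $f$ to $\bar K(t^{1/\ell})$. This gives the PCF statement. The groups agree because $\ell$ is prime to $d$, and hence to the ramification of the tower at $\infty$.

A semiconjugate quotient of an exceptional polynomial is exceptional [M], so $g$ is not exceptional. Suppose that $g-b=(x-b)^{r'}h_1^{\ell'}$ with $\ell'\geq 2$ prime to $r'$. If $b=0$, this contradicts the maximality of $\ell$. If $b\ne0$, all points of $\mu_\ell b$ are heavy for $g$. Then $\ell=2$, $g$ is odd, and $g$ satisfies (1) with $q=x^2-b^2$, a contradiction. ∎

**Corollary 2.4.** *Let $f$ be non-exceptional. Given $n$ and $m$, there is $j$ such that every normal subgroup of $\Gamma$ acting nontrivially on level $n$ is $m$-full at all vertices of level at least $j$. If $f$ is PCF, then $j$ can be chosen independently of $m$.*

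*Proof.* By Lemma 2.3 we may assume $f$ non-special. Let $M$ be the fixed field of the subgroup. Being $m$-full at $x_j$ means that $ML_j$ meets the splitting field of $f^m(x)-x_j$ only in $L_j$. Apply Lemma 2.2 with $C$ the number of critical values of $f^m$, or with $C=|P|$. ∎

For non-exceptional $f$, the cover $f^2$ is not cyclic, because it has more than one finite critical point. Hence $\Gamma$ is non-abelian, since a transitive abelian group would equal the inertia group at $\infty$.

## 3. Proof of Theorem 2

Let $v$ be an inseparable place above $p$, normalized by $v(K_v^\times)=\mathbb Z$. Fix an embedding $\bar K\subset\bar K_v$, and let $F$ be the maximal unramified extension of $K_v$. We use three known theorems.

**(CG)** [CG, §2]. Let $F_\infty/\mathbb Q_p$ be algebraic, and suppose the differents of its finite subextensions have unbounded valuation. Then the trace from any finite extension of $F_\infty$ is surjective on maximal ideals.

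**(Eq)** [Y, Theorem 3.1]. Let $t:Z\to\mathbb P^1$ be a nonconstant morphism from a smooth projective geometrically irreducible curve over a number field $K'\supseteq K$. Let $Q_i$ be distinct points whose canonical heights $\hat h_f(t(Q_i))$ tend to $0$. Then their $K'$-conjugates equidistribute on the Berkovich curve $Z^{\rm an}_{\mathbb C_v}$, towards the normalized pullback of the Dirac mass at the Gauss point. In particular, every neighbourhood of a point above the Gauss point contains a conjugate of $Q_i$ for all large $i$.

**(GR)** (Grauert and Remmert; see [Ku]). The field $\bar K(t)$ with the Gauss valuation is defectless.

### Preimages are not approximate high powers

Fix $\alpha_0\in\bar K\setminus F$ and put $D=f^{-\infty}(\alpha_0)$. Let $\lambda(x)=x$ if $v(\alpha_0)\ge0$, and $\lambda(x)=1/x$ otherwise.

**Lemma 3.1.** *The degree $[F(\alpha):F]$ is unbounded along each branch in $D$. Moreover, there is an integer $s$ with the following property. For every finite extension $F'/F$ and every $c>0$, only finitely many $\alpha\in D$ satisfy $v(\lambda(\alpha)-z^{p^s})\ge c$ for some $z\in F'(\alpha)$.*

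It is essential that $s$ does not depend on $F'$.

*Proof.* If $v(\alpha_0)<0$, conjugate by $1/x$. This turns $f$ into an integral power series on the open unit disc, whose reduction has order $d$ and is a series in $x^p$. The proof below applies to that series unchanged. So we assume $\lambda(x)=x$.

*Step 1: a bounded invariant.* For $\alpha\in D$ put $\rho(\alpha)=\max_{b\in O_F}v(\alpha-b)$. This is positive and finite. Choose $b$ attaining the maximum, and expand $f(b+X)-f(b)=\sum a_iX^i$. Let $m\ge p$ be the first index with $a_m$ a unit. Then
$$\rho(f(\alpha))\ge\min\big(\rho(\alpha)+1,\ m\rho(\alpha)\big),$$
so $\rho(\alpha)\to0$ uniformly with the level of $\alpha$.

Suppose $\rho(f(\alpha))<1$. Then $v(f(\alpha)-f(b))=m\rho(\alpha)$ lies in $(0,1)$, and hence $\rho(f(\alpha))=m\rho(\alpha)$. The equation $f(x)=f(\alpha)$ has $m$ roots in the residue class of $\alpha$, so $[F(\alpha):F(f(\alpha))]\le m$. Thus the positive integer
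$$k(\alpha)=\rho(\alpha)\,[F(\alpha):F]$$
satisfies $k(\alpha)\le k(f(\alpha))$. It is therefore bounded on $D$. Choose $s$ with $p^s>\max_D k$. The first assertion follows from $k(\alpha)\ge1$ and $\rho(\alpha)\to0$.

*Step 2: the different is unbounded along each branch $(\alpha_n)$.* Put $F_n=F(\alpha_n)$. Eventually $k(\alpha_n)$ is a constant $k$, and the degree inequality in Step 1 is then an equality. Fix $j$ with $p^j>k$. For large $n$, the roots of $f^j(x)=\alpha_{n-j}$ in the residue class of $\alpha_n$ are thus distinct and conjugate over $F_{n-j}$.

In $f^j(\alpha_n+X)-f^j(\alpha_n)$, the coefficients of degree less than $p^j$ have valuation at least $1$, while some coefficient of degree at most $d^j$ is a unit. By the Newton polygon, at least $p^j$ conjugates $\alpha'$ satisfy $v(\alpha'-\alpha_n)\ge d^{-j}$.

Write $\alpha_n-b=\phi(\varpi)$, where $b$ attains $\rho(\alpha_n)$, $\varpi$ is a uniformizer of $F_n$, and $\phi\in O_F[X]$. The coefficient of $X^k$ in $\phi$ is a unit. Let $\varpi_0,\dots,\varpi_k$ be conjugates of $\varpi$ corresponding to $k+1$ of the $\alpha'$ above. The divided difference
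$$\sum_{i=0}^k\frac{\phi(\varpi_i)-\phi(\varpi)}{\prod_{l\ne i}(\varpi_i-\varpi_l)}$$
is congruent to that coefficient, so it is a unit. Hence some denominator has valuation at least $d^{-j}$. So does the different of $F_n/F_{n-j}$. Differents multiply in towers, which proves the claim.

*Step 3: descent from $F'$ to $F$.* We may assume that $F'/F$ is Galois and $c\le1$. Put $\epsilon=c/(2p^s)$. Call $\alpha$ *good* if some integral $y\in F'(\alpha)$ has $v(\mathrm{Tr}\,y)<\epsilon$, where the trace is to $F(\alpha)$.

By Step 2 and (CG), every branch contains a good point. Preimages of good points are good, because a trace over a group is a sum of conjugates of the trace over any subgroup. A locally finite tree without an infinite branch is finite. So all but finitely many $\alpha$ are good and have $\rho(\alpha)<\epsilon$.

Suppose that such an $\alpha$ has $v(\alpha-z^{p^s})\ge c$. Every conjugate $z'$ of $z$ over $F(\alpha)$ then has $v(z'-z)\ge2\epsilon$. So $z_0=\mathrm{Tr}(yz)/\mathrm{Tr}(y)\in F(\alpha)$ has $v(z_0-z)>\epsilon$.

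Let $b$ attain $\rho(\alpha)$, and choose $b_0\in O_F$ with $v(b-b_0^{p^s})\ge1$. Then $\alpha-b$ and $(z_0-b_0)^{p^s}$ differ by an element of valuation greater than $\epsilon$. Hence $\rho(\alpha)=p^sv(z_0-b_0)$. So $p^s$ divides $k(\alpha)$, a contradiction. ∎

### A uniform restriction on covers with many lifts

**Proposition 3.2.** *There is an integer $n$, depending only on $f$, $v$ and $\alpha_0$, with the following property. Let $t:Z\to\mathbb P^1$ be a geometrically irreducible cover over any number field $K'\supseteq K$. If infinitely many $\alpha\in D$ lift to $Z(K'(\alpha))$, then the Galois closure of $\bar K(Z)/L_0$ does not contain $x_n$.*

*Proof.* Let $\Omega$ be an algebraic closure of $L_0$, with an extension $w$ of the Gauss valuation and associated absolute value $|\cdot|$. Let $E\subset\Omega$ be any conjugate of $\bar K(Z)$ over $L_0$.

We claim that the residue of $t$ is not a $p^s$-th power in the residue field of $E$. Otherwise $w(\lambda(t)-z^{p^s})>c>0$ for some $z\in E$. Enlarge $K'$ so that it contains $\alpha_0$ and $z$ is defined over it. The inequality defines a neighbourhood of a point of $Z^{\rm an}$ above the Gauss point. Canonical heights tend to zero on $D$, so by (Eq) this neighbourhood contains conjugates of almost all the given lifts. These are $K'(\alpha')$-points above infinitely many $\alpha'\in D$. Evaluating $z$ at them contradicts Lemma 3.1 with $F'=FK'$.

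The residue extension of $E/L_0$ thus has inseparable degree less than $p^s$. Let $\Omega^I$ be the inertia field of $w$ over $L_0$. The value group is divisible, so the inertia group $I$ is pro-$p$. By (GR), $[E\Omega^I:\Omega^I]$ equals that inseparable degree. Therefore $E\Omega^I$ is obtained from $\Omega^I$ by fewer than $s$ successive extractions of $p$-th roots.

We now use Dwork's device of expanding at the generic point. Define the ring homomorphism
$$\tau:\Omega\to\Omega[[X]],\qquad \tau(z)=\sum_{i\geq 0}\frac1{i!}\frac{d^iz}{dt^i}X^i .$$
For $0<r\le1$, let $\Omega_r$ be the set of $z$ such that $\tau(z)$ converges on $|X|<r$. It is a ring between $L_0$ and $\Omega$, hence a field. For $z\in\Omega_r^\times$ the series $\tau(z)$ has no zero on the disc, so
$$\Big|\frac1{i!}\frac{d^iz}{dt^i}\Big|\,r^i\le|z|\qquad(i\ge0).\tag{2}$$

The field $\Omega^I$ is generated by roots of monic integral polynomials over $L_0$ at which the derivative is a unit. By Hensel's lemma their expansions have integral coefficients. Thus $\Omega^I\subseteq\Omega_1$.

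The series $(1+X)^{1/p}$ converges for $|X|<|p|^2$. By (2), the $p$-th roots of elements of $\Omega_r$ lie in $\Omega_{r|p|^2}$. Consequently all the fields $E$, and their compositum, lie in $\Omega_r$ for $r=|p|^{2s}$.

Finally, $|x_n|\le1$, whereas $w(dx_n/dt)=-\sum_{i=1}^nw(f'(x_i))\le-n$. By (2), $x_n\notin\Omega_r$ once $n$ is large in terms of $r$. ∎

*Proof of Theorem 2.* Suppose infinitely many $\beta\in f^{-\infty}(a)$ lift. The points $\alpha$ with $K(\alpha)$ unramified at all inseparable places form a subtree without an infinite branch, hence a finite set. So we may choose $v$, the embedding and $\alpha_0\notin F$ such that infinitely many of the $\beta$ lie in $D$. Take $n$ from Proposition 3.2.

Let $j$ be large, and regard $Y$ as a cover of the $x_j$-line. Choose a Galois cover $X$ of the $t$-line dominating $Y$, with group $\Pi$. Enlarge $K'$ so that $X$, its automorphisms and its map to $Y$ are defined over $K'$.

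For each $\beta$, choose $Q\in X(\bar K)$ above its lift and put $\alpha=f^j(\beta)$. Discard the finitely many $\beta$ for which $\alpha$ is a branch point or is not in $D$. Let $H\le\Pi$ consist of the $h$ such that $hQ$ is conjugate to $Q$ over $K'(\alpha)$. Some $H$ occurs infinitely often.

Infinitely many $\alpha$ then lift to $K'(\alpha)$-points of $Z=X/H$. By Proposition 3.2, the Galois closure $M$ of $\bar K(Z)/L_0$ does not contain $x_n$.

Suppose $h\in H$ fixes the function $x_j$, and write $hQ=\sigma Q$. Then $\sigma$ fixes $\beta$, and hence the lift of $\beta$. So $h\in\mathrm{Gal}(X/Y)$. By Galois theory, $\bar K(Y)\subseteq\bar K(Z)L_j\subseteq ML_j$. Neither $n$ nor the number of branch points of $Y$ depends on $j$. This contradicts Lemma 2.2. ∎

**Corollary 3.3.** *Let $f$ be non-exceptional and $(f,a)$ wild. Fix $m$ and a finite extension $K'/K$. For all but finitely many $\alpha\in f^{-\infty}(a)$, the Galois group of $f^m(x)-\alpha$ over $K'\hat K(\alpha)$ is the whole geometric monodromy group of $f^m$.*

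*Proof.* First let $f$ be non-special. Enlarge $K'$ so that $K'\hat K/K'$ is abelian. By Corollary 2.4, $\Gamma'$ is $m$-full at some level $j$. By Theorem 2, for deep $u$ the image of $\mathrm{Gal}(\bar K/K'(u))$ contains $\Gamma_u$ on the first $j+m$ levels of $T_u$. The commutator subgroup fixes $\hat K$, and its image contains $\Gamma_u'$ on those levels. This proves the claim for all $\alpha\in f^{-j}(u)$.

If $f$ is special, apply this to the pair $(g,a^{1/\ell})$ of Lemma 2.3. We check that this pair is wild. Fixed points of $f$ are integral at an inseparable place, so the translation is harmless. Such a place is also inseparable for $g$, because $g^\ell=f(x^\ell)$ and $p\nmid\ell$. Ramification along a branch is unbounded by Lemma 3.1, so it survives the finite extension of $K$. ∎

## 4. Proof of Proposition 3

**(a)** Suppose a branch $(\alpha_n)$ lies in $F$. Then $v(a)\ge0$, since otherwise $v(\alpha_n)=v(a)/d^n$. The reduction of $f$ is bijective on the residue fields of $K_v$ and of $F$. So the residues of the $\alpha_n$ are periodic in $n$, say with period $r$. For congruent $x,y\in O_F$ we have $v(f(x)-f(y))\ge v(x-y)+1$. Hence $v(\alpha_0-\alpha_r)>n$ for all $n$, and $a$ is periodic.

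**(b)** This argument is Epstein's [Ep]. Conjugate $f$ to be monic with $f(0)=0$, and work at a place above $p\mid d$. Let $R$ be the largest absolute value of a critical point. For $0<i<d$, the coefficient of $x^i$ has absolute value at most $|d/i|R^{d-i}$, and $|d/i|<1$. If $R>1$, then $|f(x)|=|x|^d$ for $|x|\ge R$, so a critical point escapes. Thus $R\le1$ and $f\equiv x^d$, and (a) applies.

For (c) we need a lemma.

**Lemma 4.1.** *Let $f=x^d+c$ be non-exceptional and $1\ne\zeta\in\mu_d$. Then $f^j(x)-\zeta f^j(y)$ is absolutely irreducible for all $j\geq 0$.*

*Proof.* Put $t=\zeta f^j(y)$. We show by induction that $[L_i(y):\bar K(y)]=d^i$.

Every point other than $c$ has a simple preimage other than $c$. Since $\zeta^{-1}c\ne c$, the polynomial $t-c\in\bar K[y]$ has a simple zero. This proves the case $i=1$, and shows that $x_1$ has a simple zero in $L_1(y)$.

Suppose the claim holds for $i\geq 1$ but fails for $i+1$. Then $x_i-c$ is an $\ell$-th power in $L_i(y)$ for some prime $\ell\mid d$. Taking norms, $x_1-b$ is an $\ell$-th power in $L_1(y)$, where $b=f^{i-1}(c)$. In particular $b\ne0$. Conjugating over $\bar K(y)$ gives
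$$M:=L_1\big(\sqrt[\ell]{\mu x_1-b}:\mu\in\mu_d\big)\subseteq L_1(y).$$
The field $M$ has $\ell^{d-1}$ places above $t=\infty$, and $L_1(y)$ has at most $d$. Hence $d=\ell=2$.

Now $M/L_0$ is Galois of degree $8$, with finite branch points in $\{c,f(b)\}$. The field $M\cap\bar K(y)$ has degree $4$ over $L_0$, so it is $\bar K(f^{j-2}(y))$. This field is branched at the two distinct points $-c$ and $-f(c)$. Therefore $c=-f(c)$, so $c=-2$, which is excluded. ∎

**(c)** By (a) we may assume $d\ge3$. Enlarge $K$ to contain $\mu_d$. Suppose a branch $(\alpha_n)$ is unramified at all places dividing $d$.

The $\alpha_n$ are distinct and have bounded height, so their degrees are unbounded. By Kummer theory there is a root of unity $\zeta$ of prime order $p\mid d$ such that, for infinitely many $n$, some $\sigma_n\in\mathrm{Gal}(\bar K/K)$ sends $\alpha_n$ to $\zeta\alpha_n$.

Choose $v\mid p$ and $j$ with $p^j>v(1-\zeta)$. The points $(\alpha_{n+j},\sigma_n\alpha_{n+j})$ lie on the irreducible curve $f^j(y)=\zeta f^j(x)$. All their conjugates are defined over $F$, so none satisfies $0<v(y-x)<1$.

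Give $\bar K(x)$ the Gauss valuation, and consider $f^j(x+X)-\zeta f^j(x)$ as a monic polynomial in $X$. Its reduction is divisible by $X^{p^j}$, and its constant term has valuation $v(1-\zeta)$. So it has a root with valuation in $(0,1)$. The open set $0<v(y-x)<1$ thus contains a point above the Gauss point. This contradicts (Eq). ∎

## 5. The structure of $\Gamma$

In this section $f$ is any non-exceptional PCF polynomial. The group $\Gamma$ is finitely generated, and only primes at most $d$ divide its order.

By Corollary 2.4, every nontrivial normal subgroup is full at deep vertices. Such a subgroup is therefore infinite and non-abelian. In particular $\Gamma$ is not virtually solvable.

For $H\le\Gamma$, let $\mathrm{Fix}_H(u)$ be the pointwise stabilizer of $T_u$ in $H$. Let $\mathrm{Rist}(u)\le\Gamma$ be the subgroup acting trivially outside $T_u$.

**Lemma 5.1.** *If $1\ne N\trianglelefteq\Gamma$, then $\Gamma/N$ is virtually nilpotent.*

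*Proof.* Let $N$ be full at level $j$. For $u$ at that level, $N\,\mathrm{Fix}_\Gamma(u)$ contains the stabilizer of $u$. So each group $\mathrm{Fix}_\Gamma(u)\cap\mathrm{St}(j)$ has open image in $\Gamma/N$. These $d^j$ groups are normal in $\mathrm{St}(j)$ and have trivial intersection, so their iterated commutator is trivial. The intersection of their images is therefore open and nilpotent. ∎

Let $H\le\Gamma$ be full at deep vertices. By Corollary 2.4, so is every open subgroup of $H$. If $N\le H$ has open normalizer in $H$, then $N_u\trianglelefteq\Gamma_u$ for deep $u$. Going deeper, each $N_u$ is either trivial or all of $\Gamma_u$.

Let $\Sigma(N)\subseteq\partial T$ be the set of ends with infinite $N$-orbit. It is the union of the $\partial T_u$ with $N_u=\Gamma_u$, and it is open and closed. For two such subgroups,
$$\Sigma(N_1\cap N_2)=\Sigma(N_1)\cap\Sigma(N_2).\tag{3}$$
Indeed, after passing to open subgroups we may assume that $N_1$ and $N_2$ normalize each other. If both are full at $u$, taking commutators gives $(N_1\cap N_2)_u\supseteq\Gamma_u'\ne1$.

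**Lemma 5.2.** *$\mathrm{Rist}(u)\ne1$ for every vertex $u$.*

*Proof.* Let $\mathrm{St}(2)$ be full at $w$. If $\mathrm{Fix}_\Gamma(w)=1$, the stabilizer of $w$ lies in $\mathrm{St}(2)$. The splitting field of $f^2(x)-t$ then lies in some $L_j$. It is totally ramified at $\infty$, hence cyclic, which is impossible. So $\mathrm{Fix}_\Gamma(w)\neq1$.

This group has finitely many conjugates. If it were finite, they would generate a finite normal subgroup, by Dicman's lemma. Hence it is infinite, and $\Sigma(\mathrm{Fix}_\Gamma(w))\ne\emptyset$.

Let $\mathcal S$ be the family of nonempty sets $\Sigma(N)$, for $H=\Gamma$. It is $\Gamma$-invariant and closed under nonempty finite intersections. It has no minimal member. Indeed, if a member contains $\partial T_u$, the above argument applied to $\Gamma_u$ gives $w\in T_u$ such that $\Sigma(\mathrm{Fix}_\Gamma(w))$ meets $\partial T_u$; and this set misses $\partial T_w$.

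Every member of $\mathcal S$ contains a block of imprimitivity belonging to $\mathcal S$, namely a minimal nonempty intersection of its translates. So $\mathcal S$ contains blocks with arbitrarily many translates. Their stabilizers correspond to subfields of $\bigcup L_j$ of arbitrarily large degree. By Lemma 2.1, some $\Sigma(N)\in\mathcal S$ lies in a single $\partial T_u$, with $u$ at any prescribed level. Then $1\ne N\cap\mathrm{St}(m)\le\mathrm{Rist}(u)$ for large $m$. Transitivity finishes the proof. ∎

Put $R_n=\prod_u\mathrm{Rist}(u)'$, the product over level $n$. It is normal in $A$. It is nontrivial, since $\mathrm{Rist}(u)$ is a nontrivial normal subgroup of $\Gamma_u$. If $g$ moves $u$ and $r_1,r_2\in\mathrm{Rist}(u)$, then $[[g,r_1],r_2]=[r_1,r_2]$. This standard identity gives:
$$\text{a normal subgroup of $\Gamma$ acting nontrivially on level $n$ contains $R_n$.}\tag{4}$$

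**Lemma 5.3.** *There is $m_0$ such that any $H\le\Gamma$ that is $m_0$-full at every vertex equals $\Gamma$.*

*Proof.* Fix $u$ at level $1$. The group $\mathrm{Rist}(u)$ is full at some vertex, so it contains an element $g$ of infinite order. Let $g^{d!}$ act nontrivially on level $n$.

The group $\Gamma/R_n$ is finitely generated, is virtually nilpotent, and involves finitely many primes. Hence its Frattini subgroup is open. Choose $m_0\ge n$ such that $\mathrm{St}(m_0)$ maps into that Frattini subgroup.

We show by induction on $m\ge m_0$ that $H\,\mathrm{St}(m)=\Gamma$ for all $H$ as in the statement. Assume this for $m$. It then applies to both $H$ and $H_u$. Choose $h\in H$ agreeing with $g$ on level $m$. On level $m+1$, the element $h^{d!}$ is supported in $T_u$.

Now $H$ is transitive on level $1$ and $m$-full at $u$. So every $\Gamma$-conjugate of $h^{d!}$ agrees on level $m+1$ with an $H$-conjugate. By (4), $H\,\mathrm{St}(m+1)\supseteq R_n$. This subgroup also surjects onto the Frattini quotient of $\Gamma/R_n$, so it equals $\Gamma$. ∎

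## 6. Proof of Theorem 1

Finite extensions of $K$ are harmless, so assume $f$ monic. A unicritical PCF polynomial is conjugate to $x^d+c$ with $c$ an algebraic integer. Hence $(f,a)$ is wild by Proposition 3.

Put $H=G_a\cap\Gamma$. This is the image of $\mathrm{Gal}(\bar K/\hat K)$, and $[A:G_a]=[\Gamma:H]$. By Corollary 3.3 and Lemma 5.3, $H$ is full at all vertices of some level $n\geq 1$. It remains to separate the subtrees at that level. Fix a vertex $u$ of level $n$.

### A Frobenius element that singles out $u$

Let $S$ be a finite set of places outside which $f$ and $a$ are integral, and $d$ and all $a-b$, $b\in P$, are units. Outside $S$, reduction is injective on each level of $T$.

Some prime $\mathfrak Q$ of $\bar K$ outside $S$ divides some $f^k(u)-u$ with $k\geq 1$. Otherwise $f^{k-1}(u)-\beta$ would be an $S$-unit for all $k\geq 1$ and all $d$ preimages $\beta$ of $u$. The $S$-unit equation has finitely many solutions, so $u$ would be preperiodic.

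Thus $u$ is periodic modulo $\mathfrak Q$. Following its cycle backwards defines an end $\xi$ through $u$. A suitable power $\sigma\in G_a$ of the Frobenius at $\mathfrak Q$ fixes $\xi$ and all of level $n$.

Suppose $\sigma$ fixes an end through a vertex $w$ of level $n$. Then the reduction of $w$ has an infinite backward orbit in a finite field, so it is periodic. But $f^n$ is injective on periodic points, and $f^n(w)=f^n(u)$. Hence $w=u$.

### Proof of (1)

Call a vertex $w$ of level at least $n$ *tied* if $\xi\notin\Sigma(\mathrm{Fix}_H(w))$. By (3), every tied vertex has a tied child.

We claim that it has only one. Suppose $w_1\neq w_2$ are tied children of $w$. Let $\Delta\le H$ be the open subgroup fixing every child of $w$, and put $N_i=\Delta\cap\mathrm{Fix}_H(w_i)\trianglelefteq\Delta$.

The product $N_1N_2$ contains the kernel of $\Delta\to\Gamma_w$. Since $H_w=\Gamma_w$, its image contains the rigid stabilizer in $\Gamma_w$ of every child of $w$. By Lemmas 5.1 and 5.2, $\Delta/N_1N_2$ is virtually nilpotent.

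On the other hand, $\xi$ has finite orbit under each $N_i$, hence under $N_1N_2$. At a deep vertex $z$ of $\xi$ we therefore have $(N_1N_2)_z=1$ and $\Delta_z=\Gamma_z$. This makes $\Gamma_z$ virtually nilpotent, a contradiction.

So a tied vertex $w$ of level $n$ lies on a unique end consisting of tied vertices. The element $\sigma$ normalizes $H$ and fixes $\xi$ and $w$, so it fixes this end. Hence no $w\ne u$ of level $n$ is tied. By (3),
$$H\cap\mathrm{Rist}(u)=\bigcap_{w\ne u}\mathrm{Fix}_H(w)\ne1 .$$
This group is normal in $H_u=\Gamma_u$. By (4) it contains $\mathrm{Rist}(z)'$ for all deep $z\in T_u$. As $u$ was arbitrary, $H\supseteq R_m$ for some $m$. Lemma 5.1 gives (1), with $N=R_m$.

### Proof of (2) and (3)

**Lemma 6.1.** *For every $i$ there is $j\ge i$ such that $\ker(\mathrm{ab}_j)$ has finite image in $\mathrm{St}(i)^{\rm ab}$.*

*Proof.* Put $\Delta=\mathrm{St}(i)$, and choose $j\ge i$ such that $\Delta'$ is full at level $j$. Then $R_j\le\Delta'$. The group $\mathrm{St}(j)/R_j$ embeds in $\prod_u\Gamma_u/\mathrm{Rist}(u)'$, the product over level $j$. This product is finitely generated and virtually nilpotent.

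Fix a prime $\ell$ and pass to $\ell$-adic Lie algebras. The embedding gives $\mathfrak d\subseteq\mathfrak g=\bigoplus_u\mathfrak g_u$, and there is a surjection $\mathfrak d\to V=\mathrm{Lie}(\Delta^{\rm ab})$. Put
$$\mathfrak a=\bigoplus_u\mathrm{Lie}(\Gamma_u^{\rm ab}),\qquad\mathfrak k=\ker(\mathfrak g\to\mathfrak a).$$
The group $A$ acts on all these spaces by conjugation. We must show that the image $W$ of $\mathfrak d\cap\mathfrak k$ in $V$ is zero.

The group $\Gamma_u$ acts on $\mathfrak g_u^{\rm ab}$ through a finite group, with coinvariants $\mathrm{Lie}(\Gamma_u^{\rm ab})$. Since $\Delta'$ is full at each $u$, the space $\mathfrak k/[\mathfrak g,\mathfrak g]$ has no trivial constituent as a $\Delta'$-module. But $\Delta'$ acts trivially on $V$. Therefore $W$ is already the image of $\mathfrak d\cap[\mathfrak g,\mathfrak g]$.

Now use the action of $\mathrm{Gal}(\bar K/K)$ through $G_a$. Say that a Frobenius eigenvalue at $\mathfrak q$ has weight $k$ if its complex absolute values are $N\mathfrak q^{k/2}$. We ignore finitely many $\mathfrak q$ and allow finite extensions of $K$.

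The spaces $V$ and $\mathfrak g_u^{\rm ab}$ are quotients of the $\ell$-adic $H_1$ of finite étale covers of $\mathbb A^1\setminus P$. By Weil's theorem their weights lie in $\{1,2\}$. The space $\mathfrak a$ has weight $2$, because $\mathbb A^1\setminus P$ has genus zero.

It follows that $[\mathfrak g,\mathfrak g]$, and hence $W$, has weights at least $2$. Also $V/W$ is a subquotient of $\mathfrak a$. So $V$ is pure of weight $2$.

This conclusion holds for every $i$ and every base point outside $P$. Applying it at the base points $u$ shows that $\mathfrak g^{\rm ab}$ is pure of weight $2$. Then $[\mathfrak g,\mathfrak g]$ has weights at least $4$, so $W=0$. ∎

The condition in (2) is clearly necessary. Assume it holds. Choose $i$ such that $\mathrm{St}(i)$ has nilpotent image in $\Gamma/N$. By Lemma 6.1, $H\cap\mathrm{St}(i)$ has open image in $\mathrm{St}(i)^{\rm ab}$. A subalgebra of a nilpotent Lie algebra that surjects onto the abelianization is the whole algebra. So $H/N$ is open in $\Gamma/N$, proving (2).

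If no finite critical point is periodic, the multiplicities of the $f^n$ at finite points are bounded. Then $\Gamma$ is generated by finitely many inertia elements of finite order, so $\Gamma^{\rm ab}$ is finite. Now (3) follows from (2). ∎

## 7. Proof of Theorem 4

We use Jones's martingale method [J]. Call $\gamma\in\mathrm{Gal}(\hat K/K)$ *admissible* if the number of absolutely irreducible factors of $f^m(x)-f^m(y)$ that it preserves is unbounded in $m$.

Under the hypothesis of (1), every $\gamma$ is admissible. For $f=x^d+c$, Lemma 4.1 shows that $\gamma$ is admissible whenever it fixes some $\zeta\ne1$ in $\mu_d$. Fix an admissible $\gamma$.

*The generic tree.* Choose $g$ uniformly in the coset of $\Gamma$ in $A$ above $\gamma$. Let $X_n$ be its number of fixed vertices on level $n$.

For $u$ on level $n$, the group $\mathrm{St}(n)_u$ is normal in $\Gamma_u$. It is transitive on every level of $T_u$, by inertia at $\infty$. Hence $(X_n)$ is a nonnegative integer-valued martingale, and it is almost surely eventually constant.

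By Burnside's lemma for cosets, $\mathbb E(X_m^2)$ is the number of factors preserved by $\gamma$. So, given $r\ge1$, some element of the coset has $X_m>r$ for some $m$.

By Corollary 2.4 there is $j$, independent of $n$, such that $\mathrm{St}(n)$ is $m$-full on level $n+j$. Condition on any action on level $n$ with $X_n>0$. Then $g$ fixes a given vertex $j$ levels below a fixed one with probability $d^{-j}$. Its action on the next $m$ levels is then uniform in the coset above $\gamma$. So $X_{n+j+m}>r$ has conditional probability bounded below, independently of $n$.

By Lévy's zero–one law, $X_n\to r$ has probability zero. Hence $\phi_m:=\Pr(X_m>0)$ tends to $0$.

*The tree of $a$.* Now choose $g$ uniformly in the coset of $\mathrm{Gal}(\bar K/\hat K)$ above $\gamma$. By Corollary 3.3, the number of orbits of $\mathrm{Gal}(\bar K/\hat K)$ on $f^{-n}(a)$ is bounded by a constant $C$. So $g$ fixes at most $C$ points of $f^{-n}(a)$ on average.

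Fix $m$ and let $n$ be large. Suppose $g$ fixes $\alpha\in f^{-n}(a)$. By Corollary 3.3, its action on $f^{-m}(\alpha)$ is then uniform in the coset above $\gamma$. Hence $g$ fixes a point of $f^{-n-m}(a)$ with probability at most $C\phi_m$. So the probability that $g$ fixes a point on every level is zero.

Integrate over $\gamma$ and apply Chebotarev's theorem. In case (1), the density of primes modulo which $f^n(x)=a$ is solvable tends to $0$. For each $n$, this set contains all but finitely many primes dividing a nonzero $f^k(b)-a$. This proves (1).

In case (2), the same argument with $b=a$ applies to the primes with $\gcd(d,N\mathfrak q-1)>1$. At almost all other primes, $f$ permutes the residue field, so $a$ is periodic. ∎

## 8. Proof of Theorem 5

Write $d=p^k$. Suppose $f$ is non-exceptional and the stable primes of $(f,a)$ do not have density zero. Then $a$ is neither periodic nor in $P$. If $d$ is prime, $f$ is PCF by [Kö, Corollary 1.3]. So in every case $(f,a)$ is wild.

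Refine the chain of vertex stabilizers along an end to a maximal chain of open subgroups of $G_a$. By [Kö, Proposition 2.1], the proportion of full cycles drops by a fixed factor at each step, unless the step has degree $p$ and its kernel is an elementary abelian $p$-group. Only finitely many drops can occur, so $G_a$ has an open pro-$p$ subgroup.

Apply Corollary 3.3 over the fixed field of that subgroup. It shows that the geometric monodromy group of $f$ is a $p$-group. Therefore
$$f=f_1\circ\dots\circ f_k,\qquad f_i=\lambda_i(x-\gamma_i)^p+b_i,$$
and the factors can be taken over $K$, as always for polynomial decompositions in characteristic zero.

Suppose $f$ is not PCF. Then some critical value $e=f_1\circ\dots\circ f_{i-1}(b_i)$ has infinite orbit. Let $\mathfrak q$ be a stable prime outside a suitable finite set $S$. Since $f_1-a$ is irreducible modulo $\mathfrak q$, we have $p\mid N\mathfrak q-1$.

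Let $\beta$ be a root modulo $\mathfrak q$ of $f^n\circ f_1\circ\dots\circ f_{i-1}-a$. By stability, $(\beta-b_i)/\lambda_i$ is not a $p$-th power in $\mathbb F_{\mathfrak q}(\beta)$. So its norm is not a $p$-th power in $\mathbb F_{\mathfrak q}$. That norm is $\epsilon_n(f^n(e)-a)$, where $\epsilon_n\in K$ is an $S$-unit independent of $\mathfrak q$.

By [Kö, Lemma 2.5(a)], due to Bridy et al., infinitely many primes divide some $f^n(e)-a$ to an order prime to $p$. So infinitely many of these norms are independent modulo $p$-th powers. By Kummer theory and Chebotarev's theorem, the stable primes have density zero, a contradiction. Thus $f$ is a PCF composition of unicritical polynomials, as are the conjugates of $x^d$.

Conversely, in the two listed cases $A$ is finitely generated and virtually pro-$p$, so its Frattini subgroup is open. As in [BGJT], Hilbert's irreducibility theorem gives $a\in K\setminus P$ with $G_a=A$.

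A Sylow pro-$p$ subgroup containing inertia at $\infty$ is open. It embeds in the iterated wreath product of cyclic groups of order $p$. An element of that wreath product is transitive on all levels exactly when all the level characters to $\mathbb Z/p$ are nonzero on it. A finitely generated group has only finitely many characters of order $p$. So the level-transitive elements contain a nonempty open subset of $G_a$.

Only finitely many primes divide the discriminants of the $f^n(x)-a$. Chebotarev's theorem now gives a positive density of stable primes. ∎
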